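\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newcounter{para}[section]
\renewcommand{\thepara}{(\thesection.\arabic{para})}
\newcommand{\Par}[1]{\par\medskip\refstepcounter{para}\textbf{\thepara\ #1}\ }
\newcommand{\Pf}{\par\textbf{Proof.}\ }
\newcommand{\QED}{\hfill$\sharp$\par}
\newcommand{\bu}{\par$\bullet$\ }
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\reg}{{p\text{-reg}}}
\newcommand{\dep}{\operatorname{dp}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\da}{{\downarrow}}
\newcommand{\ov}{\overline}

\begin{document}

\begin{center}\Large\bf
On the degrees of the irreducible modular representations\\
of the symmetric group
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
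We show that the hook length formula gives the degree of every irreducible
modular representation of the symmetric group on $n$ letters up to a factor
$41^n$, in every characteristic, once the representations are suitably
labelled. The error is smaller for representations of small degree. In
particular, every irreducible Brauer character $\varphi$ is a constituent of
an ordinary irreducible character of degree at most $\varphi(1)^{44}$, and the
exponent tends to $1$ outside the range of exponential degrees. The proof
combines ladders of slope close to $1$ with a convexity argument for the
invariant bilinear form.
\end{abstract}

\section{Introduction}

The degree $f^\nu$ of the ordinary irreducible representation $S^\nu$ of the
symmetric group $\cS_n$ is given by the hook length formula \cite{FRT}. No
comparable formula is known in characteristic $p>0$. The irreducible modular
representations of very small degree have been classified, see
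\cite{JamMin,BruKle,Mue}, the last of these papers reaching degree $n^3$.
But degrees can grow faster than any exponential function of $n$. Our purpose
is to determine the order of magnitude of all of them, uniformly in $p$.

The main result, given in \ref{main}, is as follows. For every prime $p$ there
is an explicit surjection $\nu\mapsto D(\nu)$ from the partitions of $n$ onto
the irreducible $p$-modular representations of $\cS_n$, such that $D(\nu)$
occurs exactly once in the reduction of $S^\nu$, and
$$ 41^{-\min\{n,4m\}}\cdot f^\nu\ \leq\ \dim D(\nu)\ \leq\ f^\nu,
   \qquad\text{where } m:=n-\max\{\nu_1,\nu'_1\}. $$
Thus every ordinary irreducible representation has a modular constituent of
nearly the same degree, and every irreducible modular representation arises
in this way.

The second statement is an approximate version, for $\cS_n$, of the Fong-Swan
Theorem on $p$-solvable groups. We show in \ref{lift} that any irreducible
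module $D$ is a constituent of some $S^\nu$ with $f^\nu\leq(\dim D)^{44}$.
Moreover, $44$ may be replaced by $1+\epsilon$ unless $\dim D$ lies between two
exponential functions of $n$ which depend only on $\epsilon$. So, whatever the
degree bound, the modular representations of low degree all come from ordinary
ones of low degree. It also follows, see \ref{hecke}, that the upper bounds
obtained from Iwahori-Hecke algebras, as used in \cite{Mue}, are always correct
to the same accuracy, although James's Conjecture fails \cite{Wil}.

\bu
We describe the earlier lower bounds. Let $D^\lambda$ be the irreducible module
belonging to the $p$-regular partition $\lambda$. James \cite{JamMin} found the
asymptotics of $\dim D^\lambda$ when $n-\lambda_1$ is fixed. Effective bounds
in terms of $\lambda_1$ and the first part of the Mullineux conjugate are due
to Guralnick, Larsen and Tiep \cite[Thm.5.1]{GLT}, to Kleshchev, Morotti and
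Tiep \cite[Thm.A--C]{KMT}, and to Kleshchev, Larsen and Tiep \cite[Thm.C]{KLT}.
These are sharp or nearly so for small $n-\lambda_1$, but all of them are at
most exponential in $n$.

The closest result known to us which sees the whole of $\lambda$ is the bound
$\dim D^\lambda\geq\prod_i\lceil i/(p-1)\rceil^{\lambda_i}$ of
\cite[La.2.7]{KMT}. It falls short in two ways. It deteriorates as $p$ grows,
and equals $1$ whenever $\lambda$ has fewer than $p$ parts. Also, even for
fixed $p$, it misses $f^\lambda$ by a factor $(c\log n)^n$, with $c>0$, when
$\lambda_i$ is of order $n/(i\log n)$. These defects are removed by the two
ingredients of our proof.

\bu
The first ingredient is a change of labels. In the usual labelling the sign
representation belongs to a partition $\lambda$ with
$f^\lambda=(p-1)^{n-o(n)}$, so no estimate uniform in $p$ is possible. We
replace James's ladders \cite{JamII}, which have slope $p-1$, by ladders of
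slope close to $1$. Such ladders occur in the work of Fayers \cite{Fay} and
Millan Berdasco \cite{Mil}, and the associated counting problem is solved in
\cite{BurFei,Eva}. In Section \ref{sec:ladders} we adapt James's
regularisation argument to them, and deduce a degree bound which suffices when
all the nodes of $\nu$ are at comparable distance from the corner.

\bu
The second and main ingredient is the interleaving inequality \ref{inter},
which combines the contributions of different scales. Given a submodule for a
Young subgroup, we choose two translates of it which are not orthogonal, and
are as far apart as possible subject to this. Strict convexity of the
Euclidean sphere then exhibits a large block diagonal submatrix of the Gram
matrix of the module. This use of the sphere is reminiscent of Behrend's
construction \cite{Beh}. In Section \ref{sec:rows} we treat partitions with a
long first row, by refining the rank method of \cite{KLT}.

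\bu
An exponential error cannot be avoided, not even for large $p$. We have not
found the best constants: by \ref{sharp}, the number $41$ cannot be replaced by
anything below $\pi/2$, nor $44$ by anything below $2$.

\textbf{Open problem:} \emph{Decide whether $\pi/2$ and $2$ are the
asymptotically correct constants.}

\section{Background}

General references are \cite{JamLN,JamKer,KleBook}. Throughout, $\F$ is an
algebraically closed field of characteristic $p>0$, and modules are
finite-dimensional.

\Par{Partitions.}\label{part}
Let $\cP_n$ be the set of partitions of $n$, ordered by dominance $\unlhd$, and
let $\cP_n^\reg$ be the subset of $p$-regular ones. We write $\nu'$ for the
conjugate of $\nu$, and $\ov\nu:=[\nu_2,\nu_3,\ldots]$. We identify $\nu$ with
the set of nodes $(r,c)\in\N_0^2$ such that $c<\nu_{r+1}$; note that rows and
columns are numbered from $0$. The residue of $(r,c)$ is $c-r\in\Z/p$.

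The number $f^\nu$ counts standard $\nu$-tableaux, and $n!/f^\nu$ is the
product of the hook lengths of $\nu$. If $\nu_1=n-m$, then choosing the entries
of the first row shows that $f^\nu\leq\binom nm f^{\ov\nu}$.

\Par{Grothendieck groups.}\label{groth}
From now on $S^\nu$ denotes the Specht module over $\F$. We use the following
standard facts.

\textbf{i)} We have $[S^\nu:D^\lambda]\neq0$ only if $\nu\unlhd\lambda$, and
$[S^\lambda:D^\lambda]=1$. Hence the class $[D^\lambda]$ in the Grothendieck
group is an integral combination of the $[S^\mu]$ with $\mu\unrhd\lambda$.
Each $D^\lambda$ is self-dual, so it carries a non-degenerate invariant
bilinear form.

\textbf{ii)} We have $[S^\nu\otimes\sgn]=[S^{\nu'}]$ and
$D^\lambda\otimes\sgn\cong D^{\lambda^M}$, where $\lambda^M$ is the Mullineux
conjugate. We call $n-\max\{\lambda_1,\lambda^M_1\}$ the \emph{level} of
$D^\lambda$.

\textbf{iii)} The projective cover $P(X)$ of an irreducible module $X$ lifts to
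characteristic $0$, and the ordinary irreducible character belonging to $\mu$
occurs in the lift with multiplicity $[S^\mu:X]$.

\textbf{iv)} Let $M$ be a module for a direct product $H_1\times H_2$ of finite
groups, let $Y_i$ be an irreducible $\F H_i$-module, and let $e\in\F H_1$ be a
primitive idempotent with $eY_1\neq0$. Then $eM$ is a direct summand of
$M\da_{H_2}$, and $[M:Y_1\boxtimes Y_2]=[eM:Y_2]$.

\Par{Weights.}\label{weights}
An $\F\cS_n$-module $M$ is the direct sum of the simultaneous generalised
eigenspaces $M[w]$, for $w\in(\Z/p)^n$, of the Jucys-Murphy elements; see
\cite[Ch.11]{KleBook}. The number $\dim M[w]$ depends only on the class $[M]$,
and $\dim S^\mu[w]$ is the number of standard $\mu$-tableaux with residue
sequence $w$. If $M[w]\neq0$, then $(M\da_{\cS_k})[w_1,\ldots,w_k]\neq0$ for
$k\leq n$. Tensoring with $\sgn$ replaces $w$ by $-w$.

If $w_k-w_{k+1}\neq\pm1$, then interchanging $w_k$ and $w_{k+1}$ does not change
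$\dim M[w]$. For Specht modules this is seen by interchanging the entries $k$
and $k+1$ of a tableau, and the general case follows from \ref{groth}(i).

We need Kashiwara's embedding \cite{Kas} for the basic crystal of type
$A^{(1)}_{p-1}$, in the form given by Nakashima. The count in its last sentence
is due to Misra and Miwa \cite{MisMiw}. For $i,j\in\Z/p$ let
$C(i,j):=2\delta_{i,j}-\delta_{i,j+1}-\delta_{i,j-1}$.

\Par{Theorem: \cite[Thm.3.2, Sect.4.1]{Nak}.}\label{crystal}
{\it Let $(\iota_t)_{t\geq0}$ be a sequence in $\Z/p$ taking each value
infinitely often, with $\iota_t\neq\iota_{t+1}$. For a finitely supported
integer vector $h=(h_t)_{t\geq0}$ let
$$ \sigma_t:=h_t+\sum_{s>t}C(\iota_t,\iota_s)h_s,\qquad
   \sigma^{(i)}:=-\delta_{i,0}+\sum_{s\geq0}C(i,\iota_s)h_s .$$
If $\max\{\sigma_t;\iota_t=i\}>\sigma^{(i)}$, let $\tilde f_ih$ be obtained by
adding $1$ to $h_t$, for the smallest $t$ with $\iota_t=i$ attaining the
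maximum. Otherwise $\tilde f_ih$ is undefined. Then the vectors obtainable from
$0$ by the operators $\tilde f_i$ form the crystal $B(\Lambda_0)$. In
particular, exactly $|\cP_n^\reg|$ of them have coordinate sum $n$.}\QED

Finally, we compare hook lengths with distances from the corner.

\Par{Proposition.}\label{antihook}
{\it For $\nu\in\cP_n$ we have
$\prod_{(r,c)\in\nu}(r+c+1)\leq(27/8)^n\cdot n!/f^\nu$.}

\Pf
Let the largest square contained in $\nu$ have side $k$. A node $(r,c)$ of the
square has hook length at least $(k-1-r)+(k-1-c)+1$. So, over the square, the
product of the hook lengths is at least the product of the numbers $r+c+1$.

Suppose that row $r<k$ has $l$ nodes to the right of the square. The product of
their hook lengths is at least $l!$, while the product of their numbers $r+c+1$
is
$$ l!\cdot\binom{r+k+l}{l}\leq l!\cdot(3/2)^{r+k}\cdot3^l ,$$
by the binomial theorem for $\frac23+\frac13$. The columns below the square are
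treated in the same way. Since $2\sum_{r<k}(r+k)\leq3k^2$, the total ratio is
at most $(3/2)^{3k^2}\cdot3^{n-k^2}\leq(27/8)^n$.
\QED

\section{Ladders of arbitrary slope}\label{sec:ladders}

We fix positive integers $a,b$ with $a+b=p$, and let
$$ \Gamma:=\frac{81}{4}\cdot\frac{\max\{a,b\}}{\min\{a,b\}} .$$

\Par{Ladders and fillings.}\label{fill}
The node $x=(r,c)$ is said to lie on ladder $t(x):=ar+bc$. Define
$\iota_t\in\Z/p$ by $b\iota_t\equiv t\pmod p$. As $t(x)\equiv b(c-r)\pmod p$,
all nodes on ladder $t$ have residue $\iota_t$. The \emph{ladder vector}
$h(\nu)$ of a partition $\nu$ records the number of nodes of $\nu$ on each
ladder.

Let $h=(h_t)_{t\geq0}$ be any vector of non-negative integers with sum $n$; we
put $h_t:=0$ for $t<0$. Let $w(h)$ be the word consisting of $h_0$ letters
$\iota_0$, followed by $h_1$ letters $\iota_1$, and so on. For an
$\F\cS_n$-module $M$ let
$$ N_h(M):=\frac{\dim M[w(h)]}{\prod_t h_t!} .$$

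An \emph{$h$-filling} of $\mu\in\cP_n$ is a map $\tau\colon\mu\to\N_0$ which is
weakly increasing along rows and columns, takes each value $t$ exactly $h_t$
times, and satisfies $\tau(x)\equiv t(x)\pmod p$. A step to the right increases
$\tau$ by a non-negative number congruent to $b$, hence by at least $b$.
Likewise a step downwards increases $\tau$ by at least $a$. Thus
\begin{equation}\label{tau}
\tau-t\ \text{ is non-negative and weakly increasing along rows and columns.}
\end{equation}
In particular $\tau$ is strictly increasing. So ordering each fibre of $\tau$
arbitrarily yields a standard tableau with residue sequence $w(h)$, and each
such tableau arises exactly once. Hence $N_h(S^\mu)$ is the number of
$h$-fillings of $\mu$. By \ref{groth}(i), it follows that $N_h(M)\in\N_0$ for
all $M$.

\Par{Theorem.}\label{label}
{\it \textbf{a)} For $\nu\in\cP_n$, the module $S^\nu$ has a unique constituent
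$D(\nu)=D_{a,b}(\nu)$ on which $N_{h(\nu)}$ does not vanish. We have
$[S^\nu:D(\nu)]=1=N_{h(\nu)}(D(\nu))$.

\textbf{b)} If $[S^\mu:D(\nu)]\neq0$ and $[S^\nu:D(\mu)]\neq0$, then
$h(\mu)=h(\nu)$.

\textbf{c)} The assignment $h(\nu)\mapsto D(\nu)$ is a bijection from the
ladder vectors of the partitions of $n$ to the irreducible $\F\cS_n$-modules.}

\Pf
Let $E(h):=\sum_t t\,h_t$. If $\tau$ is an $h$-filling of $\mu$, then
\eqref{tau} gives $E(h)\geq E(h(\mu))$, with equality only if $\tau=t$, in
which case $h=h(\mu)$. Thus $N_{h(\nu)}(S^\nu)=1$, which proves (a). Under the
assumptions of (b), each of $\mu$ and $\nu$ has a filling by the ladder vector
of the other. So $E(h(\mu))=E(h(\nu))$, and (b) follows.

By (b), partitions with distinct ladder vectors give non-isomorphic modules.
To prove (c) it therefore suffices to find $|\cP_n^\reg|$ distinct ladder
vectors. By \ref{crystal}, it is enough to show that $\tilde f_ih$, if defined,
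is a ladder vector whenever $h=h(\nu)$ is.

Suppose that $\tilde f_i$ adds $1$ to $h_t$. By the choice of $t$ we have
$\sigma_t-\sigma_{t-p}>0$ if $t\geq p$, and $\sigma_t-\sigma^{(i)}>0$ if $t<p$.
In both cases the difference equals
$$ \gamma:=\delta_{t,0}+h_{t-a}+h_{t-b}-h_t-h_{t-p} .$$
Let $\chi\colon\Z^2\to\{0,1\}$ be the indicator function of $\nu$. Then
$\gamma$ is the sum, over all $(r,c)\in\N_0^2$ on ladder $t$, of
$$ \delta_{(r,c),(0,0)}+\chi(r-1,c)+\chi(r,c-1)-\chi(r,c)-\chi(r-1,c-1). $$
This expression is $1$ if $(r,c)$ is addable, is $-1$ if $(r-1,c-1)$ is
removable, and is $0$ otherwise. Hence $\nu$ has an addable node on ladder $t$,
and adding it gives a partition with ladder vector $\tilde f_ih$.
\QED

\Par{Remark.}\label{labelrem}
\textbf{a)} For $(a,b)=(1,p-1)$ we have James's ladders, and a $p$-regular
partition is determined by its ladder vector, see \cite[Sect.6.3]{JamKer}.
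Writing $D(\lambda)=D^{\lambda^*}$ thus defines a permutation of $\cP_n^\reg$
with $\lambda^*\unrhd\lambda$, which must be the identity. So
$D_{1,p-1}(\lambda)=D^\lambda$, in accordance with \cite{JamII}.

\textbf{b)} Interchanging $a$ and $b$ negates $\iota_t$, and conjugates the
ladders. Hence $D_{b,a}(\nu')\cong D_{a,b}(\nu)\otimes\sgn$.

\textbf{c)} The following is not needed below. By \eqref{tau}, $h(\nu)$ is the
lexicographically largest $h$ with $N_h(D(\nu))\neq0$. So, by
\cite[Ch.10]{KleBook}, it is the image of $D(\nu)$ under Kashiwara's embedding.
The ladder vector of $D^\lambda$ is therefore found by stripping good nodes
from $\lambda$, and applying the corresponding operators $\tilde f_i$ to $0$ in
the reverse order.

\Par{Depth.}\label{depthdef}
The \emph{depth} of ladder $t$, and of each node on it, is
$$ \dep(t):=\lfloor t/\min\{a,b\}\rfloor+1 .$$
For an irreducible $\F\cS_n$-module $X$, let $\dep(X)$ be the largest depth of
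a node in any partition $\mu$ with $[S^\mu:X]\neq0$. Symmetric groups on no
letters are ignored in what follows.

\Par{Proposition.}\label{depth}
{\it Let $X$ be an irreducible $\F\cS_n$-module.

\textbf{a)} If $N_h(X)\neq0$, then $\dep(X)\leq\max\{\dep(t);h_t\neq0\}$.

\textbf{b)} If $Y$ is an irreducible quotient of $P(X)\da_{\cS_k}$, then
$\dep(Y)\leq\dep(X)$.

\textbf{c)} We have $\dim X\geq n!/\dep(X)^n$.}

\Pf
\textbf{a)} If $[S^\mu:X]\neq0$, then $\mu$ has an $h$-filling, and \eqref{tau}
applies.

\textbf{b)} The module $P(Y)$ is a direct summand of $P(X)\da_{\cS_k}$. By
\ref{groth}(iii) and the ordinary branching rule, each $\rho$ with
$[S^\rho:Y]\neq0$ is contained in some $\mu$ with $[S^\mu:X]\neq0$.

\textbf{c)} By \ref{label} we have $X=D(\nu)$ for some $\nu$. Let $h:=h(\nu)$,
and let $n_j$ be the number of nodes of $\nu$ of depth $j$; thus $n_j=0$ for
$j>\dep(X)$. The letters of $w(h)$ coming from ladders of depth $j$ form a
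consecutive run. Distinct ladders $s,t$ of the same depth satisfy
$0<|s-t|<\min\{a,b\}$, so $s-t\not\equiv0,\pm b\pmod p$, that is
$\iota_s-\iota_t\neq0,\pm1$.

Rearranging the letters within each run thus gives
$\prod_jn_j!/\prod_th_t!$ distinct words $w$. By \ref{weights}, each of them
satisfies $\dim X[w]=\prod_th_t!$. Hence $\dim X\geq\prod_jn_j!$, and the
multinomial coefficient $n!/\prod_jn_j!$ is at most $\dep(X)^n$.
\QED

\section{Interleaving}\label{sec:inter}

The bound \ref{depth}(c) charges every node with the largest depth. We now show
that, up to a constant factor, each node may be charged with its own depth. We
first split a module according to scales.

\Par{Proposition.}\label{split}
{\it Let $D$ be an irreducible $\F\cS_n$-module with $N_h(D)\neq0$. Let
$0=K_{-1}<K_0<\cdots<K_R$ be real numbers with $\dep(t)\leq K_R$ whenever
$h_t\neq0$, and let $\alpha_j$ be the sum of the $h_t$ with
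$K_{j-1}<\dep(t)\leq K_j$. Then the restriction of $D$ to
$\cS_\alpha:=\cS_{\alpha_0}\times\cdots\times\cS_{\alpha_R}$ has a constituent
$X_0\boxtimes\cdots\boxtimes X_R$ with $\dep(X_j)\leq K_j$ for all $j$.}

\Pf
By \ref{depth}(a) we have $\dep(D)\leq K_R$. This settles the case $R=0$, and we
use induction on $R$. Let $h'$ be obtained from $h$ by replacing the entries of
depth greater than $K_{R-1}$ by $0$, and let $n':=n-\alpha_R$. As $w(h')$ is an
initial segment of $w(h)$, the restriction $D\da_{\cS_{n'}}$ has a constituent
$D'$ with $N_{h'}(D')\neq0$.

Let $e\in\F\cS_{n'}$ be a primitive idempotent with $eD'\neq0$, and let $X_R$
be an irreducible quotient of the non-zero $\F\cS_{\alpha_R}$-module $eD$. By
\ref{groth}(iv), $D'\boxtimes X_R$ is a constituent of
$D\da_{\cS_{n'}\times\cS_{\alpha_R}}$, and $X_R$ is a quotient of
$D\da_{\cS_{\alpha_R}}$. Hence $\dep(X_R)\leq K_R$ by \ref{depth}(b). Now apply
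induction to $D'$.
\QED

\Par{Theorem: Interleaving inequality.}\label{inter}
{\it Let $\kappa>0$ and $K_j:=\kappa\cdot4^j$. Let $D$ be an irreducible
$\F\cS_n$-module whose restriction to a Young subgroup
$\cS_\alpha=\cS_{\alpha_0}\times\cdots\times\cS_{\alpha_R}$ has a constituent
$X_0\boxtimes\cdots\boxtimes X_R$ with $\dep(X_j)\leq K_j$ for all $j$. Then}
$$ \dim D\geq\frac{n!}{3^n\cdot\prod_jK_j^{\alpha_j}} .$$

\Pf
\textbf{i)} Let $P:=P(X_0)\boxtimes\cdots\boxtimes P(X_R)$, and let $U$ be the
image of a non-zero homomorphism $P\to D\da_{\cS_\alpha}$.

Let $\Omega\subseteq\Z^n$ be the set of vectors having exactly $\alpha_j$
coordinates equal to $j$, for each $j\in\{0,\ldots,R\}$. The group $\cS_n$
permutes $\Omega$ transitively and preserves the standard scalar product. The
weakly increasing vector $u_0\in\Omega$ has stabiliser $\cS_\alpha$. So for
$u=gu_0$ the subspace $U_u:=gU$ is well-defined, and is a module for the
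stabiliser of $u$. Now $P\da_{\cS_{\alpha_j}}$ is a direct sum of copies of
$P(X_j)$. Hence \ref{depth}(b) gives the following, for any set $B$ of
coordinates:
\begin{equation}\label{quot}
\begin{gathered}
\text{if $u$ has constant value $j$ on $B$, then every irreducible}\\
\text{quotient of $U_u\da_{\Sym(B)}$ has depth at most $K_j$.}
\end{gathered}
\end{equation}

\textbf{ii)} Let $\langle\,,\rangle$ be a non-degenerate invariant form on $D$.
Since $D$ is irreducible it is spanned by the $U_u$, so there are
$u,v\in\Omega$ with $\langle U_u,U_v\rangle\neq0$. We choose such a pair for
which the scalar product $u\cdot v$ is minimal.

Let $G$ be the stabiliser in $\cS_n$ of $z:=v-u$. Let $H$ be the stabiliser of
$u$ in $G$, which is the common stabiliser of $u$ and $v$. For $g,g'\in G$ we
have $g'v=g'u+z$ and $gu\cdot z=u\cdot z$. If $gH\neq g'H$, then $gu$ and $g'u$
are distinct vectors of the same length as $u$, whence
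$$ gu\cdot g'v=gu\cdot g'u+u\cdot z<u\cdot u+u\cdot z=u\cdot v .$$
By minimality we conclude that $\langle gU_u,g'U_v\rangle=0$ whenever
$gH\neq g'H$.

Let $W:=U_u/\{x\in U_u;\langle x,U_v\rangle=0\}$. This is a non-zero
$\F H$-module, and $W^*$ is a quotient of $U_v\da_H$. Choose $x_i\in U_u$ and
$y_i\in U_v$, for $1\leq i\leq\dim W$, with
$\langle x_i,y_{i'}\rangle=\delta_{i,i'}$. As $g$ runs through a transversal of
$G/H$, the vectors $gx_i$ and the vectors $gy_i$ form dual families. Thus
\begin{equation}\label{block}
\dim D\geq[G:H]\cdot\dim W .
\end{equation}

\textbf{iii)} We estimate $\dim W$. Let $B_{jk}:=\{i;u_i=j,\ v_i=k\}$. Then
$H=H_1\times H_2$, where
$$ H_1:=\prod_{j\leq k}\Sym(B_{jk})\quad\text{and}\quad
   H_2:=\prod_{j>k}\Sym(B_{jk}). $$
Let $Y_1$ be an irreducible quotient of $W\da_{H_1}$, and let $e\in\F H_1$ be a
primitive idempotent with $eY_1\neq0$. Let $Y_2$ be an irreducible submodule of
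the non-zero $\F H_2$-module $eW$. By \ref{groth}(iv), $Y_1\boxtimes Y_2$ is a
constituent of $W$. Write it as the outer tensor product of irreducible
$\Sym(B_{jk})$-modules $Y_{jk}$.

If $j\leq k$, then $Y_{jk}$ is a quotient of the restriction of $W$, hence of
that of $U_u$. If $j>k$, then $Y_{jk}$ is a submodule of the restriction of
$W$; being self-dual, it is a quotient of the restriction of $W^*$, hence of
that of $U_v$. In both cases \eqref{quot} gives
$\dep(Y_{jk})\leq K_{\min\{j,k\}}$. Applying \ref{depth}(c) to each $Y_{jk}$ we
obtain
\begin{equation}\label{cell}
\dim W\geq\frac{|H|}{\prod_{i=1}^nK_{\min\{u_i,v_i\}}} .
\end{equation}

\textbf{iv)} We estimate $|G|$. If $z$ has $n_y$ coordinates equal to $y\in\Z$,
then $|G|=\prod_yn_y!$. The multinomial theorem gives
\begin{equation}\label{multi}
\frac{n!}{|G|}\cdot\prod_{i=1}^n2^{-|z_i|}
\leq\Big(\sum_{y\in\Z}2^{-|y|}\Big)^n=3^n .
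\end{equation}
Finally, $K_{\min\{u_i,v_i\}}\cdot2^{|z_i|}=\kappa\cdot2^{u_i+v_i}$. Since
$u,v\in\Omega$, the product of these numbers over all $i$ is
$\prod_jK_j^{\alpha_j}$. The assertion now follows from \eqref{block},
\eqref{cell} and \eqref{multi}.
\QED

\Par{Theorem.}\label{lower}
{\it Let $M$ be an $\F\cS_n$-module with $N_h(M)\neq0$. Then
$$ \dim M\geq\frac{n!}{6^n\cdot\prod_t\dep(t)^{h_t}} .$$
In particular, if $h=h(\nu)$, then $\dim M\geq\Gamma^{-n}\cdot f^\nu$.}

\Pf
Passing to a constituent, we may assume that $M$ is irreducible. For
$0\leq\theta<1$ let $K_j:=4^{\theta+j}$, where $j\in\N_0$. Given $d\geq1$, let
$K(d)$ be the least $K_j\geq d$. By \ref{split} and \ref{inter} we have
$$ \dim M\geq\frac{n!}{3^n\cdot\prod_tK(\dep(t))^{h_t}} .$$
Now $\log_4(K(d)/d)$ is the fractional part of $\theta-\log_4d$, whose mean
value over $\theta$ is $\frac12$. So for some $\theta$ we have
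$\prod_tK(\dep(t))^{h_t}\leq2^n\prod_t\dep(t)^{h_t}$, which proves the first
assertion.

The node $(r,c)$ has depth at most $(r+c+1)\cdot\max\{a,b\}/\min\{a,b\}$. Hence
the second assertion follows from \ref{antihook}, since
$6\cdot\frac{27}{8}=\frac{81}{4}$.
\QED

\section{Long first rows}\label{sec:rows}

If $f^\nu$ is subexponential, then \ref{lower} says nothing about $D(\nu)$. In
this case we apply it to $\ov\nu$ instead. The eigenspaces used below are those
defining the rank of a module in \cite{KLT}; we also keep track of the action
of a symmetric group on them.

\Par{Proposition.}\label{row}
{\it Let $a\leq2b$, let $m\geq1$ and $n\geq4m$.

\textbf{a)} The modules $D(\nu)$ with $\nu_1=n-m$ are precisely the $D^\lambda$
with $\lambda_1=n-m$.

\textbf{b)} If $\nu_1=n-m$, then $\dim D(\nu)\geq(6\Gamma)^{-m}\cdot f^\nu$ and
$\dim D(\nu)\geq(n/6m)^m$.}

\Pf
\textbf{i)} Let $\nu_1=n-m$, and put $h:=h(\nu)$ and $\ov h:=h(\ov\nu)$. The
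first row of $\nu$ ends on ladder $T:=b(n-m-1)\geq2bm$. Any other node of $\nu$
satisfies $r+c\leq m$, so it lies on a ladder $t\leq2bm$. Hence $h_t=0$ for
$t>T$.

Let $\tau$ be an $h$-filling of $\mu\in\cP_n$. By \eqref{tau} we have
$\mu_1\leq n-m$, and in the case of equality $\tau(0,c)=bc$ for all $c$. In
that case $\ov\tau(r,c):=\tau(r+1,c)-a$ is an $\ov h$-filling of $\ov\mu$.
Conversely, every $\ov h$-filling of $\ov\mu$ arises in this way, because
$\ov\tau(0,c)\geq bc$ by \eqref{tau}. Thus
\begin{equation}\label{rowN}
N_h(S^\mu)=\begin{cases}N_{\ov h}(S^{\ov\mu}),&\text{if }\mu_1=n-m,\\
0,&\text{if }\mu_1>n-m.\end{cases}
\end{equation}

\textbf{ii)} Let $D(\nu)=D^\lambda$. Then $\lambda\unrhd\nu$ and
$N_h(S^\lambda)\neq0$, so $\lambda_1=n-m$. As $\nu$ varies, $\ov\nu$ runs
through all of $\cP_m$, and $h$ and $\ov h$ determine each other. By
\ref{label}(c) we thus obtain $|\cP_m^\reg|$ distinct modules $D(\nu)$. This is
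also the number of $\lambda\in\cP_n^\reg$ with $\lambda_1=n-m$, which proves
(a).

\textbf{iii)} Let $q\in\{2,3\}$ be the least prime different from $p$, and let
$k:=\lfloor n/q\rfloor\geq m$. Let $A\leq\cS_n$ be generated by disjoint
$q$-cycles $g_1,\ldots,g_k$. Let $\vartheta$ be the linear character of $A$
taking $g_1,\ldots,g_m$ to a fixed primitive $q$-th root of unity, and the other
generators to $1$.

Choose a base point in each of the first $m$ cycles, and let $I_0$ be the set
of these points. We embed $\cS_m$ in $\cS_n$ so that it permutes $I_0$,
conjugates $g_1,\ldots,g_m$ correspondingly, and fixes all points outside these
cycles. Taking the $\vartheta$-eigenspace $M_\vartheta$ is then an exact functor
from $\F\cS_n$-modules to $\F\cS_m$-modules.

Let $j\leq m$, let $V$ be an $\F\cS_j$-module, and let $M$ be induced from the
$(\cS_{n-j}\times\cS_j)$-module $\F\boxtimes V$. Thus $M=\bigoplus_IV_I$, where
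$I$ runs through the $j$-subsets of $\{1,\ldots,n\}$. If $I$ misses the support
of some $g_i$ with $i\leq m$, then $g_i$ acts trivially on $V_I$, so the
$A$-orbit of $I$ contributes nothing to $M_\vartheta$. Hence $M_\vartheta=0$ for
$j<m$. For $j=m$ only the orbit of $I_0$ remains. The stabiliser
$\langle g_i;i>m\rangle$ of $I_0$ acts trivially on $V_{I_0}$, so projection
onto $V_{I_0}$ gives $M_\vartheta\cong V$.

If $\mu_1=n-j$ and $V=S^{\ov\mu}$, then by Young's rule $[M]-[S^\mu]$ is a sum
of classes $[S^\rho]$ with $\rho_1>n-j$. By induction on $j$ we obtain
\begin{equation}\label{rowT}
[(S^\mu)_\vartheta]=\begin{cases}[S^{\ov\mu}],&\text{if }\mu_1=n-m,\\
0,&\text{if }\mu_1>n-m.\end{cases}
\end{equation}

\textbf{iv)} By (a) and \ref{groth}(i), the class $[D(\nu)]$ is an integral
combination of classes $[S^\mu]$ with $\mu_1\geq n-m$. Comparing \eqref{rowN}
and \eqref{rowT} yields $N_{\ov h}(D(\nu)_\vartheta)=N_h(D(\nu))=1$. So
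$D(\nu)_\vartheta\neq0$, and \ref{lower} gives
$\dim D(\nu)_\vartheta\geq\Gamma^{-m}f^{\ov\nu}$.

The character $\vartheta$ has $(q-1)^m\binom km$ conjugates under the
normaliser of $A$. For $0\leq i<m$ we have
$(q-1)(k-i)\geq(q-1)(\frac nq-m)\geq\frac n6$. Therefore
$$ \dim D(\nu)\geq\frac{(n/6)^m}{m!}\cdot\dim D(\nu)_\vartheta .$$
Both inequalities in (b) follow, since $m!\leq m^m$ and
$f^\nu\leq f^{\ov\nu}\cdot n^m/m!$ by \ref{part}.
\QED

\section{Explicit results}

We call $(a,b)$ \emph{balanced} if
$\{a,b\}=\{\lfloor p/2\rfloor,\lceil p/2\rceil\}$. In this case $a\leq2b$ and
$b\leq2a$, so $\Gamma<41$.

\Par{Theorem: Modular hook length formula.}\label{main}
{\it Let $p$ be any prime.

\textbf{a)} Let $(a,b)$ be balanced. Then every irreducible $\F\cS_n$-module is
of the form $D(\nu)$. For all $\nu\in\cP_n$, letting
$m:=n-\max\{\nu_1,\nu'_1\}$, we have $[S^\nu:D(\nu)]=1$ and
$$ 41^{-\min\{n,4m\}}\cdot f^\nu\leq\dim D(\nu)\leq f^\nu .$$

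\textbf{b)} In the usual labelling, for $\lambda\in\cP_n^\reg$ and
$m:=n-\lambda_1$, we have}
$$ \big(21(p-1)\big)^{-\min\{n,4m\}}\cdot f^\lambda
   \leq\dim D^\lambda\leq f^\lambda .$$

\Pf
\textbf{a)} By \ref{label}, only the lower bound remains to be shown. It is
clear for $m=0$, and follows from \ref{lower} for $n<4m$. Let $n\geq4m>0$. By
\ref{labelrem}(b) we may assume that $\nu_1=n-m$, interchanging $a$ and $b$ if
necessary. Then \ref{row}(b) applies, and $6\Gamma\leq\Gamma^4$.

\textbf{b)} We argue in the same way with $(a,b)=(1,p-1)$, using
\ref{labelrem}(a).
\QED

\Par{Theorem: Approximate lifting.}\label{lift}
{\it Let $D$ be an irreducible $\F\cS_n$-module of level $l$. Then there is
$\nu\in\cP_n$ with $[S^\nu:D]=1$ such that the following hold.

\textbf{a)} We have $f^\nu\leq41^{\min\{n,4l\}}\cdot\dim D$.

\textbf{b)} We have $f^\nu\leq(\dim D)^{44}$.

\textbf{c)} For any $\epsilon>0$ there are $\delta>0$ and $\Delta>1$, depending
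only on $\epsilon$, such that $f^\nu\leq(\dim D)^{1+\epsilon}$ whenever
$\dim D\leq(1+\delta)^n$ or $\dim D\geq\Delta^n$.}

\Pf
We will have $D=D_{a,b}(\nu)$ for a balanced pair $(a,b)$. By \ref{labelrem}(b)
we may replace $D$ by $D\otimes\sgn$, so we assume that $D=D^\lambda$ with
$\lambda_1=n-l$. The case $l=0$ is clear. If $n<4l$, we take any $\nu$ with
$D=D(\nu)$. If $n\geq4l$, then by \ref{row}(a) we may take $\nu$ with
$\nu_1=n-l$. In both cases (a) follows from \ref{main}.

We have $\dim D\geq2^{l/2}$ by \cite[Thm.5.1]{GLT}. This also follows from
\cite[Thm.B, C]{KMT}, which give $\dim D\geq2\cdot3^{(l-2)/3}$ for $p\geq3$ and
$\dim D\geq2^l$ for $p=2$, together with $\dim D\geq2$ for $l\geq1$. As
$8\log_241<43$, we get $41^{4l}\leq(\dim D)^{43}$, which proves (b).

For (c), let $\Delta:=41^{1/\epsilon}$. If $\dim D\geq\Delta^n$, then
$41^n\leq(\dim D)^\epsilon$. If $\dim D\leq(1+\delta)^n$, then
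$l\leq2n\log_2(1+\delta)$. For $\delta$ small enough this gives
$n/6l\geq\Delta^4$, and in particular $n\geq4l$. Then \ref{row}(b) yields
$\dim D\geq\Delta^{4l}$, that is $41^{4l}\leq(\dim D)^\epsilon$. In both cases
(c) follows from (a).
\QED

\Par{Iwahori-Hecke algebras.}\label{hecke}
Let $D_\zeta^\lambda$, for $\lambda\in\cP_n^\reg$, be the irreducible modules of
the complex Iwahori-Hecke algebra of $\cS_n$ at a primitive $p$-th root of
unity $\zeta$. Their $p$-modular reductions satisfy
$[D_\zeta^\rho:D^\lambda]\neq0$ only if $\rho\unlhd\lambda$, and
$[D_\zeta^\lambda:D^\lambda]=1$. Moreover, see \cite[Ch.6]{Mat},
$$ [S^\nu:D^\lambda]=\sum_\rho[S^\nu:D_\zeta^\rho]\cdot[D_\zeta^\rho:D^\lambda]. $$

\textbf{Corollary.} {\it If $D^\lambda$ has level $l$, then}
$$ \dim D^\lambda\leq\dim D_\zeta^\lambda\leq
   \min\big\{41^{\min\{n,4l\}}\cdot\dim D^\lambda,\ (\dim D^\lambda)^{44}\big\}. $$

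\Pf
By \ref{lift} and its proof, it suffices to show that $D^\lambda=D_{a,b}(\nu)$
implies $[S^\nu:D_\zeta^\lambda]\neq0$. Fix $(a,b)$, and for each $\lambda$
choose any $\nu$ with $D(\nu)=D^\lambda$. Choose $\rho=\rho(\lambda)$ with
$[S^\nu:D_\zeta^\rho]\neq0$ and $[D_\zeta^\rho:D^\lambda]\neq0$.

If the same $\rho$ occurs for $D(\mu)$ and $D(\nu)$, then both modules are
constituents of both $S^\mu$ and $S^\nu$, so they are isomorphic by
\ref{label}. Thus $\lambda\mapsto\rho(\lambda)$ is a permutation of
$\cP_n^\reg$ with $\rho(\lambda)\unlhd\lambda$, and hence is the identity.
\QED

\Par{Alternating and covering groups.}
An irreducible module $V$ for the alternating group embeds into an irreducible
$\F\cS_n$-module of dimension at most $2\dim V$. So, by \ref{lift}, $V$ is a
constituent of an ordinary irreducible representation of degree at most
$2\cdot41^n\cdot\dim V$.

Now let $p$ be odd, and let $V$ be an irreducible spin module for a double
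cover of $\cS_n$. Let $B$ be a reduction of an ordinary basic spin
representation, so that $\dim B\leq2^{n/2}$. Then $V\otimes B$ is an
$\F\cS_n$-module, and if $D$ is an irreducible quotient of it, then $V$ embeds
into $D\otimes B^*$. Applying \ref{lift} to $D$ shows that $V$ is a constituent
of an ordinary irreducible representation of degree at most $82^n\cdot\dim V$.

\Par{Remark.}\label{sharp}
We show that the errors in \ref{main} and \ref{lift} are of the right kind. If
$[S^\nu:D^\lambda]\neq0$, then $\nu_1\leq\lambda_1$ and $\nu'_1\leq\lambda^M_1$.
By \cite{GiaMis}, if $\beta>1$ is fixed and $\nu_1,\nu'_1\leq n/\beta$, then
$f^\nu\geq(\beta-o(1))^n$.

\textbf{a)} For $p=2$ the basic spin module has dimension
$2^{\lfloor(n-1)/2\rfloor}$ and $\lambda_1\leq\frac n2+1$, see
\cite[(5.5)]{Mue}. Every $S^\nu$ containing it thus has
$f^\nu\geq(2-o(1))^n$. So the exponent in \ref{lift}(b) is at least $2$, and the
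exponential range has to be excluded in \ref{lift}(c).

\textbf{b)} Let $p\geq5$, let $e:=(p-1)/2$, and let $\lambda=[k^e]$ with
$k\to\infty$. Then $D^\lambda$ is completely splittable, and its dimension is at
most $\big(\sin(e\pi/p)/\sin(\pi/p)\big)^n$, see \cite{KleCS,Mth}. The partition
$\lambda^M$ is completely splittable with $p-e$ parts, so
$\lambda^M_1\leq n/(p-e)+e$. Every $S^\nu$ containing $D^\lambda$ thus has
$f^\nu\geq(e-o(1))^n$, whence
$$ \big(f^\nu/\dim D^\lambda\big)^{1/n}\geq(p-1)\sin\frac{\pi}{2p}-o(1). $$
Since $(p-1)\sin\frac{\pi}{2p}\to\frac\pi2$ as $p\to\infty$, no constant below
$\pi/2$ can replace $41$ in the factor $41^n$, whichever labelling is used.

\end{document}
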